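\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[equation]{Question}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\car}{\operatorname{char}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\ovl}{\overline}
\newcommand{\wt}{\widetilde}

\title{Period and index over quasi-finite base fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a function field in one variable with a quasi-finite base field, the index of every central simple algebra is equal to its period. In characteristic different from $2$, such a function field has $u$-invariant $4$. The proof shows that a counterexample gives rise to a henselian valuation.

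\medskip\noindent
{\sc Classification (MSC 2020):} 11E04, 12G05, 12J10, 14H60, 16K50
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. The \emph{period} $\per(\alpha)$ of a class $\alpha\in\Br(F)$ is its order, and its \emph{index} $\ind(\alpha)$ is the degree of the division algebra representing it. If $F$ is nonreal and $\car(F)\neq 2$, then the \emph{$u$-invariant} $u(F)$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$.

For a function field in one variable $F/k$, one would like to bound these quantities in terms of the finite extensions of $k$. In general it is not even known whether $u(k(X))$ is finite when $u$ is bounded on those extensions; see \cite[Chap.~XIII, Sect.~6]{Lam05} for this circle of questions.

When $k$ is finite, class field theory shows that period and index coincide over $F$, and that $u(F)=4$ in odd characteristic. A field is called \emph{quasi-finite} if it is perfect with absolute Galois group $\widehat{\zz}$. Local class field theory holds for such residue fields \cite[Chap.~XIII]{Ser79}, and one may ask whether the two global statements hold for such base fields. This is known for pseudo-finite fields, where Efrat's Hasse principle \cite{Efr01} applies, and for $\mathbb{C}(\!(t)\!)$, for instance by patching \cite{HHK09}. Becher and Gupta \cite{BG} studied quadratic forms over $k(X)$ for base fields $k$ of cohomological $2$-dimension one.

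The usual arguments do not reach an arbitrary quasi-finite field. The Hasse principle for $\Br(F)$ with respect to the places of $F/k$ fails already for $k=\mathbb{C}(\!(t)\!)$. Tsen--Lang theory is not available, as Ax \cite{Ax65} constructed perfect fields with procyclic absolute Galois group which are not $C_1$. Nor does cohomological dimension suffice. Colliot-Th\'el\`ene and Madore \cite{CM04} found a field $k$ of cohomological dimension one with a pair of quadratic forms in five variables having no nontrivial common zero, and then $u(k(X))>4$, by the Amer--Brumer Theorem \cite{Bru78}. To our knowledge, no finite bound on $u(k(X))$ has been known for general quasi-finite $k$. We settle the problem for these base fields.

\begin{thm*}
Let $k$ be a quasi-finite field and $F/k$ a function field in one variable. Then $\ind(\alpha)=\per(\alpha)$ for all $\alpha\in\Br(F)$. If $\car(k)\neq 2$, then $u(F)=4$.
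\end{thm*}

This is contained in Theorem~\ref{main} and Corollary~\ref{u4}. As applications, we obtain Serre's Conjecture~II for $F$ in characteristic $0$, including type $E_8$, and a sharp bound on $u(F)$ for base fields with abelian Sylow $2$-subgroups. The finiteness question for arbitrary base fields is not answered here.

Working at one prime $p$, we may assume that the base field has absolute Galois group $\zz_p$. From a class of period $p$ and larger index we produce families of curves without rational points. These force a relation between $p$th power classes, and the relation yields a henselian valuation. We then pass to the residue field by means of Mehmeti's local-global principle \cite{Meh19}, in the manner of \cite{BDGMZ23} and \cite{BDM25}.

The idea of deforming a bundle away from a reducible cover is due to de Jong \cite{dJ04}. The use of unirational families of twisted bundles on curves follows Lieblich \cite{Lie08}, and smoothing conjugate rational curves over a large field goes back to Koll\'ar \cite{Kol99}. Our construction of the valuation is in the tradition of \cite{AEJ87}, although it uses transvections instead of rigid elements.

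We refer to \cite{GS17} for central simple algebras and to \cite{EP05} for valuations.

\section{Power classes and henselian valuations}

We fix a prime $p$. For a field $K$, we denote by $\ovl{K}$ an algebraic closure and by $G_K$ the absolute Galois group. We call $K$ a \emph{$\zz_p$-field} if $K$ is perfect and $G_K\simeq\zz_p$. We say that $K$ is \emph{existentially closed} in an extension $K'$ if every finitely generated $K$-subalgebra of $K'$ has a $K$-homomorphism to $K$.

Let $K$ be a $\zz_p$-field. Its finite extensions form a chain $K=K_0\subset K_1\subset\cdots$ with $[K_m:K]=p^m$. In particular, every polynomial over $K$ of degree less than $p$ splits into linear factors. The field $K$ is infinite and nonreal, and $\Br(K)=0$. Since $G_K$ is a pro-$p$ group, $K$ is large \cite{Jar03}. By \cite[Prop.~1.1]{Pop96}, this means that
\begin{equation}\label{large}
K \text{ is existentially closed in } K(\!(\varepsilon)\!).
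\end{equation}

\emph{Up to the end of Section~\ref{S:hens}, $K$ is a $\zz_p$-field with $\car(K)\neq p$.}

We set $L=K_1$. The field $K$ contains the group $\mu_p$ of $p$th roots of unity. By Kummer theory, $K^\times/K^{\times p}$ and $L^\times/L^{\times p}$ have order $p$, and $K^\times\subseteq L^{\times p}$. We fix a homomorphism $\chi:L^\times\to\zz/p\zz$ with kernel $L^{\times p}$.

\begin{thm}\label{valuation}
Let $\theta,\theta'\in L\smallsetminus K$ be not conjugate over $K$. Assume that $\chi(\theta-x)=\chi(\theta'-x)$ for all $x\in K$. Then $K$ carries a nontrivial henselian valuation.
\end{thm}

\begin{proof}
Let $g$ and $h$ be the minimal polynomials of $\theta$ and $\theta'$, and set $r=h/g$. Let $R$ be the subring of $K$ generated by the values $r(x)$ for $x\in K$. The main point is to show that $R\neq K$.

Let $\ell:L\to K$ be the coefficient of $\theta^{p-1}$ in the basis $1,\theta,\dots,\theta^{p-1}$, and let $V=\ker(\ell)$. For $x\in K$ we set
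$$w_x=\frac{h(\theta)}{\theta-x}\qquad\text{and}\qquad T_x:L\to L,\quad z\mapsto z-\ell(z)w_x.$$
The polynomial $(h-r(x)g)/(X-x)$ has degree less than $p$ and takes the value $w_x$ at $\theta$. Hence $\ell(w_x)=1-r(x)$ and $\ell\circ T_x=r(x)\ell$. As $T_x$ is the identity on $V$ and $r(x)\neq 0$, the map $T_x$ is a $K$-linear automorphism of $L$.

We claim that $\chi(T_xz)=\chi(z)$ for all $z\in L^\times$. We may assume that $\ell(z)=1$, so that $z=f(\theta)$ with $f\in K[X]$ monic of degree $p-1$. Set $q=(X-x)f$. Both $q$ and $q-h$ are nonzero and split into linear factors, the latter because its degree is less than $p$. The hypothesis therefore gives
$$\chi(q(\theta))=\chi(q(\theta'))=\chi((q-h)(\theta'))=\chi((q-h)(\theta)).$$
Subtracting $\chi(\theta-x)$, we obtain $\chi(z)=\chi(z-w_x)$, as claimed.

For $w\in V$, let $U_w$ be the map $z\mapsto z+\ell(z)w$. The elements $w\in V$ for which $U_w$ preserves $\chi$ form an additive subgroup $W$ of $V$. For $x,y\in K$ and $w\in V$ one computes that
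$$T_x^{-1}U_wT_x=U_{r(x)w}\qquad\text{and}\qquad (T_yT_x)^{-1}T_xT_y=U_{\ell(w_y)w_x-\ell(w_x)w_y}.$$
By the first identity, $W$ is an $R$-module. Since $h(\theta)\neq0$, any $p$ distinct values of $x$ give a $K$-basis $(w_x)$ of $L$. Fixing $y$ with $\ell(w_y)\neq 0$, we see from the second identity that $W$ spans $V$ over $K$.

Suppose that $R=K$. Then $W=V$, so $\chi$ is constant on $\ell^{-1}(1)$. Applying this to $(\theta-x)^{p-1}$, we find that $\kappa=\chi(\theta-x)$ does not depend on $x\in K$. Choose $x$ such that $(X-x)^p-g$ has degree $p-1$. Then $0=\chi((\theta-x)^p)=(p-1)\kappa$, so $\kappa=0$. But $L^\times$ is generated by $K^\times$ and the elements $\theta-x$, and $\chi$ is nontrivial. This contradiction shows that $R\neq K$.

Next we show that $K$ is the fraction field of $R$. The rational function $r$ has degree $p\neq\car(K)$, so there is $x_0\in K$ with $r'(x_0)\neq 0$. Let $y\in K$. By Hensel's Lemma, the conditions
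$$r(x_1)-r(x_0)=y\,(r(x_2)-r(x_0)),\qquad r(x_2)\neq r(x_0)$$
can be satisfied in $K(\!(\varepsilon)\!)$ with $x_2=x_0+\varepsilon$. By \eqref{large} they can be satisfied in $K$, so $y$ is a fraction of elements of $R$.

Hence $R$ is not a field. By Chevalley's Theorem, there is a nontrivial valuation $v$ on $K$ with $v(r(x))\geq 0$ for all $x\in K$. The same inequalities hold for all coarsenings of $v$. Suppose that no nontrivial coarsening of $v$ is henselian. Then the henselization of each of them contains $L$.

If $v$ has a coarsening of rank $1$, then $K$ is dense in the corresponding henselization. This is impossible, because $r$ is bounded on $K$ and has a pole at $\theta$. Otherwise, every finite subset of the value group lies in a proper convex subgroup. We then choose a nontrivial coarsening $w$ for which the coefficients of $g$ and $h$ are integral and their resultant is a unit. As $\theta$ lies in the henselization, $g$ has a root in the residue field of $w$. For a lift $x\in K$ of this root we have $w(g(x))>0=w(h(x))$, which is again impossible.
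\end{proof}

Given a valuation $v$ on $K$, we write $vK$ for its value group and $Kv$ for its residue field. We call a henselian valuation $v$ on $K$ \emph{inert} if all extensions $K_m/K$ are unramified. In that case $vK$ is divisible.

\begin{prop}\label{residue}
Let $v$ be a henselian valuation on $K$. Then either $Kv$ is algebraically closed, or $v$ is inert and $Kv$ is a $\zz_p$-field.
\end{prop}

\begin{proof}
Set $k=Kv$. For every prime $q$, the group $K^\times/K^{\times q}$ is finite, and hence so is $k^\times/k^{\times q}$. If $\car(k)=q$ and $b\in k\smallsetminus k^q$, then the elements $b+x$ with $x\in k^q$ represent infinitely many classes in this group. Therefore $k$ is perfect. Since $K$ is nonreal, so is $k$. Hence $G_k$ is a torsion-free quotient of $G_K$, so it is trivial or equal to $G_K$.
\end{proof}

\section{Twisted bundles on curves}

In this and the next two sections, we fix a smooth projective geometrically integral curve $C$ over $K$, with function field $F$, and a class $\alpha\in\Br(F)$ with $p\alpha=0$. For a field extension $E/K$, we denote by $\alpha_E$ the image of $\alpha$ in $\Br(E(C))$.

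By the Merkurjev--Suslin Theorem, $\alpha$ is a sum of symbols of degree $p$. Hence there is a Galois extension $F'/F$, whose group $\Delta$ is a finite elementary abelian $p$-group, such that $\alpha$ comes from a class in $H^2(\Delta,\mu_p)$. Let $\wt\Delta$ be the corresponding central extension of $\Delta$ by $\mu_p$. Let $C'$ be the normalization of $C$ in $F'$. This is a smooth projective curve over $K$, on which $\wt\Delta$ acts through $\Delta$. It need not be geometrically connected, but $H^0(C',\mc{O})^\Delta=K$. As $|\wt\Delta|$ is invertible in $K$, taking invariants is exact.

Let $T$ be a $K$-scheme. By a \emph{twisted bundle over $T$} we mean a $\wt\Delta$-equivariant vector bundle on $C'\times T$ on which $\mu_p$ acts by scalar multiplication.

\begin{prop}\label{index}
Let $E/K$ be a field extension and $d\geq 1$. There exists a twisted bundle of rank $d$ over $E$ if and only if $\ind(\alpha_E)$ divides $d$. If $K$ is existentially closed in $E$, then $\ind(\alpha_E)=\ind(\alpha)$.
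\end{prop}

\begin{proof}
The generic fibre of a twisted bundle of rank $d$ is a module of reduced dimension $d$ over a crossed product algebra with class $\pm\alpha_E$. Conversely, given such a module, the sum of the $\wt\Delta$-translates of a lattice in it is a twisted bundle of rank $d$. This proves the first statement. The second follows because a twisted bundle over $E$ is defined over a finitely generated $K$-subalgebra.
\end{proof}

Let $\mc{E}$ be a twisted bundle of rank $p$ over a noetherian $K$-scheme $T$. Its determinant is a $\Delta$-equivariant line bundle. Let $\End_0(\mc{E})$ be the bundle of endomorphisms of trace zero and $\pi:C'\times T\to T$ the projection. We set
$$\mc{T}(\mc{E})=\bigl(R^1\pi_*\End_0(\mc{E})\bigr)^\Delta.$$
Since $C'$ is a curve, this coherent sheaf commutes with arbitrary base change.

\begin{prop}\label{family}
There exist a $\Delta$-equivariant line bundle $\Lambda$ on $C'$, integers $m\geq a\geq 1$, a twisted bundle $\mc{E}$ of rank $p$ over $K_a$, and a twisted bundle $\mc{U}$ of rank $p$ over a projective space $P$ of positive dimension over $K_m$, with the following properties.
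\begin{enumerate}
\item We have $\det\mc{E}\simeq\Lambda\otimes_KK_a$ and $\det\mc{U}\simeq\Lambda\boxtimes\mc{O}_P(p-1)$.
\item For every $\sigma\in\Gal(K_a/K)$, there is a point $e_\sigma\in P(K_m)$ at which $\mc{U}$ restricts to $\mc{E}\otimes_{K_a,\sigma}K_m$.
\item There is a map from a finite direct sum of copies of $\mc{O}_P(1)$ to $\mc{T}(\mc{U})$ which is surjective at all the points $e_\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z$ be the reduced divisor consisting of the points $x\in C'(\ovl{K})$ with nontrivial stabilizer $\Delta_x$. For $x\in Z$, the group $\Delta_x$ acts on the fibre of $\mc{O}(-Z)$ at $x$ by a faithful character $\omega_x$, so it has order $p$. Its preimage in $\wt\Delta$ is abelian and has exactly $p$ characters extending the inclusion $\mu_p\to\ovl{K}{}^\times$. We call a twisted bundle of rank $p$ over $\ovl{K}$ \emph{balanced} if its fibre at each $x\in Z$ is the sum of these $p$ characters.

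The product of these characters is trivial on $\mu_p$, so it equals $\omega_x^{n_x}$ with $0\leq n_x<p$. The integer $n_x$ is constant on the orbits of $\Delta\times G_K$, because $\Delta$ is abelian and $\mu_p\subseteq K$. Hence $\Lambda=\mc{O}(-\sum_{x\in Z} n_xx)$ is a $\Delta$-equivariant line bundle defined over $K$.

We now work over $\ovl{K}$. By Tsen's Theorem and Proposition~\ref{index}, there is a twisted line bundle $\mc{M}$. Set
$$\mc{A}_0=\bigoplus_{i=1}^{p-1}\mc{M}(-iZ)\qquad\text{and}\qquad\mc{E}=\mc{A}_0\oplus\bigl(\Lambda\otimes(\det\mc{A}_0)^{-1}\bigr).$$
Then $\mc{E}$ is a balanced twisted bundle with determinant $\Lambda$. We choose $a\geq1$ such that $\mc{M}$, and hence $\mc{E}$, is defined over $K_a$. The conjugates $\mc{E}_\sigma$ for $\sigma\in\Gal(K_a/K)$ are also balanced with determinant $\Lambda$.

Let $H$ be the pullback to $C'$ of a divisor of large degree on $C$. Set $\mc{A}=\mc{A}_0(-H)$ and $\mc{B}=\Lambda\otimes(\det\mc{A})^{-1}$. By Serre vanishing and Riemann--Roch on $C$, we may assume that the space $Q=\operatorname{Ext}^1(\mc{B},\mc{A})^\Delta$ has dimension at least $2$ and that, for all $\sigma$,
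\begin{equation}\label{vanishing}
\operatorname{Hom}(\mc{E}_\sigma,\mc{A})^\Delta=0\qquad\text{and}\qquad\operatorname{Ext}^1(\mc{A},\mc{E}_\sigma)^\Delta=0.
\end{equation}
We may further assume that, at every point $x\in C'(\ovl{K})$, each $\Delta_x$-invariant map between the fibres comes from an equivariant map $\mc{A}\to\mc{E}_\sigma$.

At a point outside $Z$, the non-injective maps between the fibres have codimension $2$. At a point of $Z$, some invariant map is injective, since $\mc{E}_\sigma$ is balanced. Therefore a general equivariant map $\mc{A}\to\mc{E}_\sigma$ is injective on all fibres. Comparing determinants, we see that its cokernel is $\mc{B}$. This extension does not split, by \eqref{vanishing}, so it defines a point $e_\sigma$ of the projective space $P$ of lines in $Q$.

Over $P$ we have the universal extension
$$0\to\mc{A}\boxtimes\mc{O}_P(1)\to\mc{U}\to\mc{B}\boxtimes\mc{O}_P\to0,$$
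which satisfies (1) and (2). It gives an exact sequence
$$0\to\Hom(\mc{B},\mc{A})\boxtimes\mc{O}_P(1)\to\End_0(\mc{U})\to\Hom(\mc{A}\boxtimes\mc{O}_P(1),\mc{U})\to0.$$
By \eqref{vanishing}, the induced map $Q\otimes\mc{O}_P(1)\to\mc{T}(\mc{U})$ is surjective at each $e_\sigma$. Finally, all these data are defined over $K_m$ for some $m\geq a$.
\end{proof}

\section{Curves without rational points}

We keep the data from Proposition~\ref{family} and set $n=p^m$. We choose $c\in L^\times\smallsetminus L^{\times p}$ and $\theta\in L\smallsetminus K$, and we denote by $g$ the minimal polynomial of $\theta$ over $K$.

For $0\leq j<n$, we define a scheme $\mc{Y}_j$ over $\pp^1_K\times\mathbb{A}^1_K$, with coordinates $t$ and $s$, by Weil restriction. Over $t\neq\infty$, its points in a $K$-algebra $B$ are the triples $(z,t,s)\in(L\otimes_KB)\times B\times B$ with
\begin{equation}\label{curve}
z^n=c\,(st-\theta)^j\,(t-\theta)^{n-j}.
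\end{equation}
Over $t\neq0$, we divide this equation by $t^n$ and use $z/t$ as the unknown. Over $\ovl{K}$, the equation \eqref{curve} amounts to the extraction of $p$ roots of order $n$. Hence $\mc{Y}_j$ is finite and flat over $\pp^1\times\mathbb{A}^1$, and it is a flat projective family of curves over $\mathbb{A}^1$. The fibre at $s=1$ does not depend on $j$, and we denote it by $Y$.

\begin{prop}\label{special}
The curve $Y$ is reduced, and all its closed points have degree at least $n$ over $K$. Its normalization $\nu:\wt{Y}\to Y$ is an isomorphism away from the fibre over $g(t)=0$. As a scheme over $\pp^1_K$, the curve $\wt{Y}$ is a disjoint union of projective lines over finite extensions of $K_m$.
\end{prop}

\begin{proof}
Let $Y_0$ be the finite \'etale $K$-scheme obtained by Weil restriction from $z^n=c$. Away from $g(t)=0$, the substitution $z\mapsto z/(t-\theta)$ identifies $Y$ with $\pp^1\times Y_0$. Being flat over $\pp^1$, the curve $Y$ is therefore reduced, with normalization $\pp^1\times Y_0$.

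Let $E$ be the residue field of a closed point of $Y$. At this point, at most one of the $p$ conjugates of $\theta$ is equal to $t$. Hence $EL$ contains an $n$th root of a conjugate of $c$. The polynomial $X^n-c$ is irreducible over $L$, because $c\notin L^{\times p}$ and, if $p=2$, because $\sqrt{-1}\in L$. Thus $[EL:L]\geq n$, whereby $[E:K]\geq n$. This applies in particular to the points of $Y_0$, which is the fibre over $t=\infty$.
\end{proof}

\begin{prop}\label{glue}
There exist a twisted bundle $\mc{V}$ of rank $p$ over $Y$ and a line bundle $\mc{N}$ on $Y$ such that $\det\mc{V}\simeq\Lambda\boxtimes\mc{N}$ and
$$H^2(C'\times Y,\End_0(\mc{V}))^\Delta=0.$$
\end{prop}

\begin{proof}
Let $\mathfrak{c}\subseteq\mc{O}_{\wt{Y}}$ be the ideal sheaf of the divisor $g(t)^N=0$, where $N\geq 1$ is so large that $\nu_*\mathfrak{c}\subseteq\mc{O}_Y$. It defines finite subschemes $\wt{S}\subset\wt{Y}$ and $S\subset Y$, and
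$$\mc{O}_Y=\nu_*\mc{O}_{\wt{Y}}\times_{\nu_*\mc{O}_{\wt{S}}}\mc{O}_S.$$
By Proposition~\ref{special}, we can make $\wt{Y}$ into a $K_m$-scheme. Since $K_a/K$ is separable, we can also make $S$ into a $K_a$-scheme. Each connected component of $\wt{S}$ thereby receives two structures of a $K_a$-scheme, and the one coming from $S$ differs from the other by a unique $\sigma\in\Gal(K_a/K)$.

By interpolation, there is a $K_m$-morphism $\gamma:\wt{Y}\to P$ whose restriction to each component of $\wt{S}$ is the constant map with the corresponding value $e_\sigma$. We may take $\gamma$ of degree $e\geq pN$ on every component of $\wt{Y}$.

By the choice of $\gamma$, the twisted bundles $\gamma^*\mc{U}$ over $\wt{Y}$ and $\mc{E}\otimes_{K_a}\mc{O}_S$ over $S$ become isomorphic over $\wt{S}$. By Milnor patching, they glue to a twisted bundle $\mc{V}$ over $Y$ with $\nu^*\mc{V}\simeq\gamma^*\mc{U}$. The line bundle $\det\mc{V}\otimes\Lambda^{-1}$ is obtained by gluing line bundles that come from $\wt{Y}$ and $S$ along an equivariant isomorphism. Since $H^0(C'\times\wt{S},\mc{O})^\Delta=H^0(\wt{S},\mc{O})$, it comes from a line bundle $\mc{N}$ on $Y$.

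By the Leray spectral sequence, it remains to show that $H^1(Y,\mc{T}(\mc{V}))=0$. By base change and the projection formula, we have
$$\nu_*\mathfrak{c}\otimes\mc{T}(\mc{V})\simeq\nu_*\bigl(\mathfrak{c}\otimes\gamma^*\mc{T}(\mc{U})\bigr),$$
and the natural map from this sheaf to $\mc{T}(\mc{V})$ is surjective outside $S$. Each component of $\wt{Y}$ meets $\wt{S}$, so its image under $\gamma$ contains some $e_\sigma$. Hence Proposition~\ref{family}\,(3) yields a map
$$\nu_*\bigl(\mathfrak{c}\otimes\gamma^*\mc{O}_P(1)\bigr)^{\oplus b}\to\mc{T}(\mc{V}),$$
for some $b$, whose cokernel has finite support. Such a map is surjective on $H^1$. On each of the projective lines forming $\wt{Y}$, the line bundle $\mathfrak{c}\otimes\gamma^*\mc{O}_P(1)$ has degree $e-pN\geq0$, so its $H^1$ vanishes.
\end{proof}

\begin{thm}\label{nonhenselian}
If $\ind(\alpha)>p$, then $K$ carries a nontrivial henselian valuation.
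\end{thm}

\begin{proof}
Set $\varepsilon=s-1$ and fix $j$. We first extend $\mc{V}$ to a twisted bundle over $\mc{Y}_j\times_{\mathbb{A}^1}\Spec K[\![\varepsilon]\!]$. Since $Y$ is a curve, $\mc{N}$ has compatible extensions $\mc{N}_i$ to the infinitesimal neighbourhoods $\varepsilon^{i+1}=0$ of $Y$ in $\mc{Y}_j$.

Suppose that $\mc{V}$ has been extended to a twisted bundle $\mc{V}_i$ over the $i$th neighbourhood, with $\det\mc{V}_i\simeq\Lambda\boxtimes\mc{N}_i$. We apply the deformation theory of vector bundles \cite[Sect.~4.5]{HL10}, which holds equivariantly because $|\wt\Delta|$ is invertible in $K$. The obstruction to extending $\mc{V}_i$ lies in
$$H^2(C'\times Y,\End(\mc{V}))^\Delta=H^2(C'\times Y,\End_0(\mc{V}))^\Delta\oplus H^2(C'\times Y,\mc{O})^\Delta,$$
where the trace splits because $p\neq\car(K)$. The first summand is zero. The trace of the obstruction is the obstruction to extending $\det\mc{V}_i$, which vanishes. So $\mc{V}_i$ extends. As the trace is surjective on the invariant parts of $H^1$, we can modify the extension so that its determinant is $\Lambda\boxtimes\mc{N}_{i+1}$. The resulting formal bundle is algebraic, by Grothendieck's Existence Theorem.

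The bundles so obtained for $0\leq j<n$ are all defined over one finitely generated $K[s]$-subalgebra $B$ of $K(\!(\varepsilon)\!)$. We may assume that $s(s^p-1)$ is invertible in $B$. By \eqref{large}, there is a $K$-homomorphism $B\to K$. Let $\lambda$ be the image of $s$. Then $\lambda\neq0$, $\lambda^p\neq1$, and for every $j$ there is a twisted bundle of rank $p$ over the fibre of $\mc{Y}_j$ at $s=\lambda$. Since $\ind(\alpha)>p$, Proposition~\ref{index} shows that none of these fibres has a $K$-rational point.

Consider $x\in K$ and set $y=(\lambda x-\theta)/(x-\theta)$. Suppose that $\chi(y)\neq0$. Then $y$ generates $L^\times/L^{\times p}$, and hence also $L^\times/L^{\times n}$. Thus $cy^j\in L^{\times n}$ for some $j$ with $0\leq j<n$. This gives a $K$-rational solution of \eqref{curve} with $t=x$ and $s=\lambda$, which we have just excluded.

Therefore $\chi(\lambda x-\theta)=\chi(x-\theta)$ for all $x\in K$. Setting $\theta'=\theta/\lambda$ and using that $\chi(K^\times)=0$, we get $\chi(\theta'-x)=\chi(\theta-x)$ for all $x\in K$. Since $\lambda^p\neq1$, the norms of $\theta$ and $\theta'$ differ, so these elements are not conjugate. Now Theorem~\ref{valuation} applies.
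\end{proof}

\section{Passing to the residue field}\label{S:hens}

We say that a field $k$ \emph{satisfies $(\ast)$} if, over every function field in one variable over $k$, every Brauer class of period $p$ has index $p$. Algebraically closed fields satisfy $(\ast)$, by Tsen's Theorem. So does every perfect field $k$ of characteristic $p$. Indeed, for a function field in one variable $E/k$, the extension $E^{1/p}/E$ has degree $p$ and splits all classes of period $p$.

Suppose that $K$ is complete with respect to a valuation $v$ of rank $1$. We use the following result of Mehmeti \cite[Cor.~3.18]{Meh19}. Let $X$ be a smooth $F$-variety with an action of a connected rational linear algebraic group $G$, such that $G(E)$ is transitive on $X(E)$ for every field extension $E/F$ with $X(E)\neq\emptyset$. Then $X(F)\neq\emptyset$, provided that $X$ has a point over the completion $F_w$ for every rank-$1$ valuation $w$ on $F$ which extends $v$ or is trivial on $K$. Applied to a generalized Severi--Brauer variety, this shows that $\ind(\alpha)\leq p$ as soon as $\alpha$ has index at most $p$ over all these completions.

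\begin{prop}\label{complete}
Assume that $K$ is complete with respect to a valuation $v$ of rank $1$, that $Kv$ satisfies $(\ast)$, and that $v$ is inert or $\car(Kv)\neq p$. Then $\ind(\alpha)\leq p$.
\end{prop}

\begin{proof}
Let $w$ be a valuation as above, and set $E=F_w$ and $\kappa=Ew$. Let $\beta$ be the image of $\alpha$ in $\Br(E)$. We assume that $\beta\neq0$ and show that $\ind(\beta)\leq p$.

If $w$ is trivial on $K$, then $\kappa/K$ is finite. If $w$ extends $v$, then by \cite[Theorem~3.4.3]{EP05} there are two possibilities. Either $\kappa/Kv$ is algebraic and $wE/vK$ has rational rank at most $1$, or $\kappa/Kv$ is a function field in one variable and $wE/vK$ is finite. Recall that inertial lifting embeds $\Br(\kappa)$ into $\Br(E)$ and preserves the index \cite[Sect.~2]{JW90}.

Assume first that $v$ is inert. By Tsen's Theorem, $\beta$ is split by $E'=K_iE$ for some $i$. The extension $E'/E$ is cyclic and unramified, say of degree $d$. Hence $\beta$ is the class of a cyclic algebra $(E'/E,\tau,b)$ with $b\in E^\times$.

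If $w$ extends $v$ and $\kappa/Kv$ is transcendental, then $wE=vK$ is divisible. We may then take $b$ to be a unit. So $\beta$ is lifted from $\Br(\kappa)$, and $(\ast)$ gives $\ind(\beta)\leq p$.

Otherwise $\kappa$ is algebraic over a $\zz_p$-field, so $\Br(\kappa)=0$, and multiplying $b$ by a unit does not change $\beta$. Since $p\beta=0$, the element $b^p$ is a norm from $E'$, whereby $w(b)\in(d/p)\,wE$. Thus we may take $b$ to be a $(d/p)$th power. Then $\beta$ is the class of a cyclic algebra of degree $p$.

Assume now that $v$ is not inert. By Proposition~\ref{residue}, $Kv$ is algebraically closed, and by hypothesis its characteristic is not $p$. Hence $|vK/p\,vK|=|K^\times/K^{\times p}|=p$. The case where $w$ is trivial on $K$ is treated as before, so let $w$ extend $v$. Then $\Br(\kappa)=0$, so a symbol of degree $p$ whose two entries are units is trivial over $E$. We write $\beta$ as a sum of symbols and use their bilinearity, together with the relation $(b,b)=(-1,b)$.

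If $wE/vK$ is finite, then $|wE/p\,wE|=p$, and we obtain that $\beta=(b_1,b_2)$ with a unit $b_1$. Otherwise $\kappa=Kv$ and $|wE/p\,wE|\leq p^2$. Then $E^\times/E^{\times p}$ is generated by two elements $b_1,b_2$, and $\beta$ is a multiple of $(b_1,b_2)$. In both cases $\ind(\beta)\leq p$.
\end{proof}

\begin{prop}\label{henselian}
Let $v$ be a henselian valuation of rank $1$ on $K$ such that $Kv$ satisfies $(\ast)$. Then $\ind(\alpha)\leq p$.
\end{prop}

\begin{proof}
By Proposition~\ref{index}, it suffices to find a $\zz_p$-field $K'$ in which $K$ is existentially closed and to which Proposition~\ref{complete} applies.

If $\car(Kv)\neq p$, we take for $K'$ the completion of $K$. It is perfect and has the same absolute Galois group and residue field as $K$. Since $K$ is perfect, every finitely generated $K$-subalgebra of $K'$ is contained in a smooth one. The latter has a $K$-point, because $K$ is henselian and dense in $K'$.

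Assume now that $\car(Kv)=p$, so that $\car(K)=0$. Let $(K^*,v^*)$ be an $\aleph_1$-saturated elementary extension of $(K,v)$. Then $v^*$ is henselian. Moreover, $K^*$ is a $\zz_p$-field, since this only depends on the number of extensions of each finite degree.

Let $v_0$ be the coarsening of $v^*$ given by the convex hull of $vK$, and set $K'=K^*v_0$. The valuation $v_0$ is henselian and trivial on $K$. As $\car(K')=0$, there is a $K$-embedding $K'\to K^*$. Hence $K$ is existentially closed in $K'$. The group $G_{K'}$ is a quotient of $G_{K^*}$ and surjects onto $G_K$, so $K'$ is a $\zz_p$-field.

The valuation induced by $v^*$ on $K'$ has a coarsening $v'$ of rank $1$, which extends $v$. By \cite[Theorem~1.13]{AK16}, saturation implies that $(K',v')$ is maximal, with value group isomorphic to $\zz$ or $\mathbb{R}$. The first case is excluded, because $K'^\times$ is divisible by all primes other than $p$. Thus $(K',v')$ is complete and defectless with divisible value group. As $K'$ is not algebraically closed, neither is $K'v'$. By Proposition~\ref{residue}, $v'$ is inert and $K'v'$ is perfect. Since $\car(K'v')=p$, this residue field satisfies $(\ast)$.
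\end{proof}

\section{The index and the $u$-invariant}

We now drop the standing assumptions on $K$, $F$ and $\alpha$.

\begin{prop}\label{Zp}
Every $\zz_p$-field satisfies $(\ast)$.
\end{prop}

\begin{proof}
Let $K$ be a $\zz_p$-field, $F/K$ a function field in one variable and $\alpha\in\Br(F)$ with $p\alpha=0$. We may assume that $\car(K)\neq p$. Replacing $K$ by a finite extension, we may assume that it is algebraically closed in $F$.

Let $\delta(K)$ be the transcendence degree of $K$ over its prime field, increased by $1$ if $\car(K)=0$. We first treat the case $\delta(K)<\infty$, by induction. Suppose that $\ind(\alpha)>p$. By Theorem~\ref{nonhenselian}, $K$ has a nontrivial henselian valuation. By \cite[Theorem~3.4.3]{EP05}, it has finite rank, so it has a coarsening $v$ of rank $1$, and $\delta(Kv)<\delta(K)$. The valuation $v$ is henselian. By Proposition~\ref{residue} and the induction hypothesis, $Kv$ satisfies $(\ast)$. This contradicts Proposition~\ref{henselian}.

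In general, we choose a finitely generated subfield of $K$ over which the curve of $F/K$, the class $\alpha$, the relation $p\alpha=0$ and the extension $K_2/K$ are defined. Let $k$ be its algebraic closure in $K$. Then $k$ is perfect, and $G_k$ is a quotient of $\zz_p$ of order at least $p^2$. By the Artin--Schreier Theorem, $k$ is a $\zz_p$-field. Since $\delta(k)<\infty$, the class $\alpha$ comes from a class of index at most $p$.
\end{proof}

\begin{thm}\label{main}
Let $k$ be a field such that the Sylow $p$-subgroups of $G_k$ are procyclic. If $\car(k)=p$, assume that $k$ is perfect. Let $F/k$ be a function field in one variable. Then $\ind(\alpha)=\per(\alpha)$ for every $\alpha\in\Br(F)$ whose period is a power of $p$.
\end{thm}

\begin{proof}
Assume first that $\per(\alpha)=p$. We may suppose that $k$ is algebraically closed in $F$. Let $K\subseteq\ovl{k}$ be the fixed field of a Sylow $p$-subgroup of $G_k$. Then $K$ is perfect, and the finite subextensions of $FK/F$ have degree prime to $p$. So $\alpha$ keeps its index over $FK$. If $G_K$ is infinite, then Proposition~\ref{Zp} gives $\ind(\alpha)=p$. If $G_K$ is finite, then its order is at most $2$, and we conclude by Tsen's Theorem.

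Now let $\per(\alpha)=p^e$ with $e>1$. By the first case, $p^{e-1}\alpha$ is split by an extension $E/F$ of degree $p$. Over $E$, which is again a function field in one variable over $k$, the period of $\alpha$ divides $p^{e-1}$. By induction, so does its index. Hence $\ind(\alpha)$ divides $p^e$.
\end{proof}

By primary decomposition, this proves the first part of the theorem in the introduction. The second part is contained in the next statement.

\begin{cor}\label{u4}
Let $k$ be a field with $\car(k)\neq2$ such that the Sylow $2$-subgroups of $G_k$ are isomorphic to $\zz_2$. Then $u(F)=4$ for every function field in one variable $F/k$. Furthermore, any two quadratic forms in five variables over $k$ have a nontrivial common zero.
\end{cor}

\begin{proof}
The field $F$ has a discrete valuation whose residue field is finite over $k$. This residue field has a finite extension containing a nonsquare, and such extensions occur, up to odd degree, among the residue fields of places of $F/k$. More precisely, let $\kappa$ be the residue field of a place. A suitable finite separable extension $k'/\kappa$ of odd degree has a quadratic extension, whose character generates $H^1$ of a Sylow $2$-subgroup. Since the Sylow $2$-subgroups of all finite quotients of $G_\kappa$ are cyclic, these quotients have normal $2$-complements, by Burnside's Theorem. So this character comes from $G_\kappa$, and $\kappa$ itself contains a nonsquare. Springer's Theorem on discretely valued fields now gives $u(F)\geq4$.

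Let $\varphi$ be a regular $5$-dimensional form over $F$. Choose $d\in F^\times$ such that $\varphi\perp\langle-d\rangle$ has trivial discriminant. This is an Albert form. Its Clifford invariant has index at most $2$, by Theorem~\ref{main}, so it is isotropic, by Albert's Theorem. Hence $\varphi\simeq\psi\perp\langle d\rangle$, where $\psi$ is similar to a $2$-fold Pfister form. Since $F$ has cohomological $2$-dimension at most $2$, all $3$-fold Pfister forms over $F$ are hyperbolic. Therefore $\psi$ is universal, and $\varphi$ is isotropic.

By the Amer--Brumer Theorem \cite{Bru78}, two forms $q_1,q_2$ over $k$ have a nontrivial common zero if $q_1+Xq_2$ is isotropic over $k(X)$. This gives the last statement.
\end{proof}

Henselian valuations allow us to go beyond procyclic groups.

\begin{cor}\label{abelian}
Let $k$ be a field with $\car(k)\neq2$ such that the Sylow $2$-subgroups of $G_k$ are isomorphic to $\zz_2^d$, where $d\geq0$. Then $u(F)\leq2^{d+1}$ for every function field in one variable $F/k$.
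\end{cor}

\begin{proof}
By Springer's Theorem on extensions of odd degree, we may assume that $k$ is perfect and $G_k\simeq\zz_2^d$. For $d=0$ the statement is due to Tsen, and for $d=1$ it is Corollary~\ref{u4}.

Let $d\geq2$. As $G_k$ is an abelian pro-$2$ group which is not procyclic, $k$ has a henselian valuation $v$ with $\car(kv)\neq2$ and $vk\neq2\,vk$; see \cite[Sect.~5.4]{EP05}. Writing $[vk:2\,vk]=2^b$, we have $G_{kv}\simeq\zz_2^{d-b}$. By the main result of \cite{BDM25}, $u(F)$ is at most $2^b$ times the supremum of the $u$-invariants of function fields in one variable over $kv$. We conclude by induction on $d$.
\end{proof}

The bound is attained for $k=\mathbb{C}(\!(t_1)\!)\dots(\!(t_d)\!)$ and $F=k(X)$.

\begin{cor}
Let $k$ be a quasi-finite field of characteristic $0$ and $F/k$ a function field in one variable. Then $H^1(F,G)$ is trivial for every semisimple simply connected algebraic group $G$ over $F$.
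\end{cor}

\begin{proof}
By \cite[Theorem~1.2]{CGP04}, this holds over any field of characteristic $0$ with the following three properties: it has cohomological dimension at most $2$, period and index agree over all its finite extensions, and its maximal abelian extension has cohomological dimension at most $1$. For $F$, the first property is clear and the second is given by Theorem~\ref{main}. The third holds because the maximal abelian extension of $F$ contains $F\ovl{k}$.
\end{proof}

Our argument relies on twisted bundles on curves, and it leaves open the case of higher transcendence degree.

\begin{qu}
Let $k$ be a quasi-finite field with $\car(k)\neq2$, and let $F/k$ be a finitely generated extension of transcendence degree $d\geq2$. Is $u(F)=2^{d+1}$?
\end{qu}

\end{document}
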